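\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cla}[thm]{Claim}
\newtheorem*{Classical}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pf}{\mathrm{pf}}
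\newcommand{\Ha}{\mathrm{Ha}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Purity up to isogeny for abelian schemes and locally free lattices in $F$-isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be an abelian scheme defined outside codimension two on a smooth variety $X$ of characteristic $p$. Its $\ell$-adic Tate modules and its $F$-isocrystal extend to $X$. We prove, for every $p$, that $A$ need not extend even up to isogeny. In our first example $X$ is projective and the extended convergent $F$-isocrystal has no locally free lattice. Thus the question of Esnault and Shiho on such lattices has a negative answer for $F$-isocrystals of geometric origin on smooth projective varieties. In the second example $A$ is an abelian surface over a punctured surface, and its $p$-divisible group does not extend up to isogeny over the complete local ring.
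\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field and $X$ a smooth variety over $k$. Let $Z\subset X$ be a closed subset of codimension at least two and $A$ an abelian scheme over $X\setminus Z$. For a prime $\ell$ invertible in $k$, the Zariski--Nagata theorem extends the Tate module $T_\ell A$ to $X$. In characteristic zero one can extend $A$ itself.

\begin{Classical}[Grothendieck {\cite[\S 4]{Gr66}}]
If $k$ has characteristic zero, then $A$ is the restriction of an abelian scheme over $X$.
\end{Classical}

From now on $k$ has characteristic $p>0$. The proposition then fails, by the example of Raynaud, Ogus and Gabber (see \cite[\S 6]{dJO97}, and \cite{VZ10} for mixed characteristic). In its simplest form, one takes a supersingular elliptic curve $E$ and divides $E\times E$, over the punctured $(u,v)$-plane, by the copy of $\alpha_p$ in the direction $(u:v)$. This family is isogenous to a constant one, so an isogeny repairs the failure.

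The rational invariants of $A$ give no obstruction to such a repair. By the purity theorem of Kedlaya and Shiho, the Dieudonn\'e isocrystal $\D(A)\otimes\Q$ extends uniquely to a convergent $F$-isocrystal $\cE_A$ on $X$. In addition, Krishnamoorthy and P\'al \cite{KP21} have answered a question of Grothendieck by extending abelian schemes by means of their $p$-divisible groups. It is therefore natural to ask whether the proposition holds up to isogeny. We distinguish three versions of the conclusion.
\begin{list}{}{\setlength{\leftmargin}{3.2em}\setlength{\labelwidth}{2.7em}}
\item[(Ab)] The generic fibre of $A$ is isogenous to that of an abelian scheme over $X$.
\item[(BT)] The generic fibre of $A[p^\infty]$ is isogenous to that of a $p$-divisible group over $X$.
\item[(Cr)] The isocrystal $\cE_A$ has a \emph{locally free lattice}: there is a locally free crystal $L$ on $X$ with $L\otimes\Q\cong\cE_A$. No compatibility with Frobenius is required.
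\end{list}
We have (Ab) $\Rightarrow$ (BT), and (BT) $\Rightarrow$ (Cr) by Theorem \ref{known} below.

Condition (Cr) is an instance of a basic question about isocrystals. Every isocrystal on $X$ comes from a coherent crystal, which may be taken reflexive. Hence locally free lattices exist on curves, and in general outside codimension two \cite[Lemma 2.5.1]{Cr87}. They also exist for unit-root $F$-isocrystals \cite{Cr87} and for iterated extensions of isocrystals of rank one \cite[\S 2]{ES18}. Esnault and Shiho ask whether they always exist (\cite[Introduction]{ES19}; see also \cite{Es15}). For $F$-isocrystals the question is whether the convergent category is, up to Tate twists, the isogeny category of $F$-crystals in vector bundles. Kedlaya \cite[Remark 2.3 and \S 3]{Ke22} warns against assuming this, without giving an example there, and for this reason he uses a separate argument for the purity of Newton strata. Our first theorem shows that even the weakest of the three conditions can fail.

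\begin{thm}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$. There exist a smooth projective variety $X$ over $k$, a smooth closed subscheme $Z\subset X$ of codimension two and a principally polarized abelian scheme $A$ over $X\setminus Z$ with the following properties.
\begin{enumerate}
\item[(1)] The abelian scheme $A$ extends to the blow-up of $X$ along $Z$.
\item[(2)] The convergent $F$-isocrystal $\cE_A$ on $X$ has no locally free lattice. In particular no Tate twist of $\cE_A$ comes from a locally free $F$-crystal, and {\rm (Ab)} and {\rm (BT)} fail.
\end{enumerate}
For any prime $\ell\equiv-1\pmod{8p}$, one can take $A$ of relative dimension $2\ell$ and $X$ of dimension $\ell^3+2$.
\end{thm}

The proof is given in \S 3. We construct a cycle of rational curves in the supersingular locus of a Siegel modular variety, with an action of a group $\Gamma$ of order $\ell$. Along each curve the Dieudonn\'e lattice changes by the same non-zero virtual representation of $\Gamma$. We then put the curves on a surface, join consecutive ones by curves fixed by $\Gamma$, and contract them on a Galois cover. An equivariant locally free lattice would be constant along the contracted curves, and its class relative to the Dieudonn\'e lattice would be constant along the fixed curves. This is impossible on a closed cycle.

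To remove the group, we multiply by a Godeaux--Serre variety and take the quotient. The quotient may carry more lattices than the equivariant ones. We control them by a recurrence for characteristic classes modulo $\ell$ (Proposition \ref{recurrence}).

That obstruction is global. For (Ab) and (BT) there is also a local one, which already appears for abelian surfaces over a surface.

\begin{thm}\label{local}
Let $k$ be an algebraically closed field of characteristic $p>0$. There exist a smooth quasi-projective surface $X$ over $k$, a closed point $x$ and a principally polarized abelian surface $A$ over $X\setminus\{x\}$, extending to the blow-up at $x$, with the following property. Put $R=\widehat{\cO}_{X,x}$ and $\K=\mathrm{Frac}(R)$. Then $A_{\K}[p^\infty]$ is not isogenous to the generic fibre of a $p$-divisible group over $R$. In particular $A_{\K}$ is not isogenous to the generic fibre of an abelian scheme over $R$.
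\end{thm}

\begin{cor}\label{slopes}
There is a convergent $F$-isocrystal of rank four on a smooth surface, with slopes in $[0,1]$ at every point, which is not Zariski locally the Dieudonn\'e isocrystal of a $p$-divisible group.
\end{cor}

These two statements are proved in \S 4.

\begin{rem}
Several of our tools have well-known origins. The rational curves are variants of the families of Moret-Bailly \cite{MB81}. The $K$-theory class of a pair of Witt vector lattices, and the chains used to compute it, come from the work of Zhu \cite{Zh17} and Bhatt--Scholze \cite{BS17} on the Witt vector affine Grassmannian. The transfer of an obstruction from a classifying space to a variety goes back to Serre \cite{Se58} and Atiyah--Hirzebruch \cite{AH62}; Antieau and Williams \cite{AW15} applied it to purity for torsors. The monodromy computation in \S 4 follows the method of Igusa \cite{Ig68}.
\end{rem}

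\begin{notation}
A variety is an integral separated $k$-scheme of finite type. We write $W$ for Witt vectors. Crystals are crystals of finitely presented modules on the crystalline site over $W(k)$, and isocrystals are crystals up to isogeny. On a smooth variety, an isocrystal with an isomorphism from its pullback by the absolute Frobenius is the same as a convergent $F$-isocrystal \cite[Theorem 2.2]{Ke22}. We denote by $\D$ the contravariant Dieudonn\'e crystal of an abelian scheme or a $p$-divisible group. It is locally free and commutes with base change \cite{BBM82}. We write $F$ for Frobenius and $\omega$ for the bundle of invariant differentials.
\end{notation}

\section{Preliminaries on lattices and coverings}

We first state the general results that we use.

\begin{thm}\label{known}
\begin{enumerate}
\item[(1)] {\rm (de Jong, Kedlaya, Shiho; see \cite[\S 5]{Ke22})} Let $U$ be a dense open subset of a smooth variety $X$. Restriction of convergent $F$-isocrystals from $X$ to $U$ is fully faithful. It is an equivalence if $X\setminus U$ has codimension at least two.
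\item[(2)] {\rm (de Jong \cite[Corollary 1.2]{dJ98})} Over a noetherian normal integral $\F_p$-scheme, a homomorphism between the generic fibres of two $p$-divisible groups extends uniquely.
\item[(3)] {\rm (Gabber; see \cite[Theorem 2.1]{IT14})} Let $\ell\ne p$ be a prime. Every projective variety is the image of a smooth projective variety under a generically finite morphism of degree prime to $\ell$.
\item[(4)] {\rm (Serre \cite[Proposition 15 and its proof]{Se58})} For a finite group $G$ and $d\ge1$, the projective space of some linear representation of $G$ contains a smooth $G$-stable complete intersection of dimension $d$ on which $G$ acts freely.
\end{enumerate}
\end{thm}

The reference for (2) treats discrete valuation rings. The general case follows because a noetherian normal domain is the intersection of its localizations at the primes of height one.

\subsection{The relative class of two lattices}

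Fix an odd prime $\ell\neq p$ and a primitive $\ell$-th root of unity $\zeta\in k$. We write $H^*$ for \'etale cohomology with coefficients in $\F_\ell$ and use $\zeta$ to trivialize Tate twists.

For a projective variety $V$, let $V_\pf$ be its perfection and $\cW_V=W(\cO_{V_\pf})$. A \emph{Witt bundle} on $V$ is a locally free $\cW_V$-module of finite rank. A locally free crystal gives a Witt bundle by evaluation on Witt vectors of perfect rings, compatibly with morphisms and pullbacks. We write $K_0(V_\pf)$ for the Grothendieck group of vector bundles on $V_\pf$.

\begin{lem}\label{class}
Let $V$ be a smooth projective variety. To Witt bundles $H,H'$ on $V$ with an identification $H[1/p]=H'[1/p]$ one can attach a class $[H:H']\in K_0(V_\pf)$ such that:
\begin{enumerate}
\item[(1)] $[H:H'']=[H:H']+[H':H'']$;
\item[(2)] if $H'\subset H$ and $H/H'$ is a vector bundle on $V_\pf$, then $[H:H']=[H/H']$;
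\item[(3)] the class commutes with pullback along morphisms of smooth projective varieties.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Spec R\subset V$ be an affine open subset. The ring $W_n(R_\pf)$ is the direct limit of a smooth lift of $R$ over $W_n(k)$ along a lift of Frobenius. The transition maps are flat, so this ring is coherent. Hence the finitely presented $\cW_V$-modules killed by a power of $p$ form an abelian category $\mathcal T_V$.

An object of $\mathcal T_V$ has a finite filtration whose quotients are finitely presented $\cO_{V_\pf}$-modules. Such a module comes by flat pullback from a finite stage of the perfection, so it has a finite resolution by vector bundles. By d\'evissage and resolution, $K_0(\mathcal T_V)=K_0(V_\pf)$. Put
\[
[H:H']=[H/p^aH']-[H'/p^aH']\qquad(a\gg0).
\]
This is independent of $a$ and satisfies (1) and (2).

Let $b:V'\to V$ be a morphism as in (3). For $Q\in\mathcal T_V$, consider the sheaves $\mathcal{T}or_i^{\cW_V}(Q,\cW_{V'})$ on $V'$. If $Q$ is a vector bundle, they vanish for $i>0$ and equal $b^*Q$ for $i=0$, because $\cW_{V'}$ has no $p$-torsion. By the filtrations and resolutions above, for any $Q$ they lie in $\mathcal T_{V'}$ and vanish for large $i$. Their alternating sum is additive in $Q$, so it equals $b^*[Q]$. If $Q=H/H'$, the higher terms vanish, since $b^*H'\to b^*H$ is still injective. This proves (3).
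\end{proof}

Vector bundles on $V_\pf$ have Chern classes in $H^*(V_\pf)=H^*(V)$. Let
\[
s_j:K_0(V_\pf)\longrightarrow H^{2j}(V)
\]
be the additive map which sends a vector bundle to the sum of the $j$-th powers of its Chern roots. Thus $s_0$ is the rank. Since the coefficients are $\F_\ell$, we have
\begin{equation}\label{power}
s_{\ell j}(\beta)=s_j(\beta)^\ell\qquad(\beta\in K_0(V_\pf)).
\end{equation}
The next proposition is the constraint imposed by local freeness.

\begin{prp}\label{recurrence}
Let $V$ be a smooth projective variety and let $H'\subset H$ be Witt bundles of rank $r$ on $V$ with $H'[1/p]=H[1/p]$. Then
\[
\sum_{i=0}^r(-1)^ic_i(H/pH)\,s_{j-i}([H:H'])=0\qquad\text{for all }j\ge r.
\]
\end{prp}

\begin{proof}
Let $\kappa$ be the function field of $V_\pf$. Over the discrete valuation ring $W(\kappa)$, choose a chain of lattices
\[
H\otimes W(\kappa)=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_e=H'\otimes W(\kappa)
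\]
with quotients of length one. We construct inductively projective varieties $V_a\to V$ whose perfections have function field $\kappa$, and Witt bundles $H_a$ on $V_a$ with generic fibre $\Lambda_a$. Pullbacks are omitted from the notation.

Start with $V_0=V$ and $H_0=H$. After replacing $V_a$ by a finite stage of its perfection, the bundle $H_a/pH_a$ and its generic quotient $\Lambda_a/\Lambda_{a+1}$ descend to $V_a$. Let $V_{a+1}$ be the closure of the resulting rational section of the projective bundle of quotients of rank one. On $(V_{a+1})_\pf$ we have a surjection from $H_a$ to a line bundle $L_a$, and we let $H_{a+1}$ be its kernel. Locally $H_a$ has a basis $v_1,\dots,v_r$ such that $v_1$ generates $L_a$ and the other vectors map to zero. Then $pv_1,v_2,\dots,v_r$ is a basis of $H_{a+1}$, which is therefore a Witt bundle.

On $V_e$ we have $H_e=H'$. Indeed, a local transition matrix between them lies in $\mathrm{GL}_r(W(R)[1/p])$ and in $\mathrm{GL}_r(W(\kappa))$ for a perfect domain $R\subset\kappa$, and $W(R)[1/p]\cap W(\kappa)=W(R)$.

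Apply Theorem \ref{known}-(3) to $V_e$. We obtain a smooth projective variety $V'$, generically finite over $V$ of degree prime to $\ell$. By the projection formula $H^*(V)\to H^*(V')$ is injective, so we may compute on $V'$. There $[H:H']=\sum_a[L_a]$ by Lemma \ref{class}. The exact sequences
\[
0\to L_a\xrightarrow{\ p\ }H_{a+1}/pH_{a+1}\to H_a/pH_a\to L_a\to0
\]
show that all the $H_a/pH_a$ have the same Chern classes. As $L_a$ is a quotient of $H_a/pH_a$, we get
\[
\sum_{i=0}^r(-1)^ic_i(H/pH)\,c_1(L_a)^{r-i}=0 .
\]
Multiply by $c_1(L_a)^{j-r}$ and sum over $a$.
\end{proof}

\subsection{Lattices on Godeaux--Serre varieties}\label{GS}

Let $G$ be a finite $\ell$-group and $T$ a complete intersection of dimension $d$ as in Theorem \ref{known}-(4). Let $K\subset G$ be an elementary abelian subgroup. We regard $K^\vee=\mathrm{Hom}(K,k^\times)$ as an $\F_\ell$-vector space. The bundle $\cO(1)$ is $G$-linearized and defines a class $\eta\in H^2(T/K)$.

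By the weak Lefschetz theorem, $H^*(T)$ agrees with $\F_\ell[\eta]$ in degrees less than $d$. The Hochschild--Serre spectral sequence then shows that
\[
H^*(K,\F_\ell)[\eta]\longrightarrow H^*(T/K)
\]
is bijective in degrees less than $d$. The quotient of $H^*(K,\F_\ell)$ by its nilradical is $\Sym(K^\vee)$, with $K^\vee$ in degree two. Passing to this quotient and setting $\eta=0$ gives maps
\[
\rho_K:H^{2j}(T/K)\longrightarrow\Sym^j(K^\vee)\qquad(2j<d).
\]
In this range they are compatible with products, with restriction to subgroups and with conjugation by $G$. We normalize them so that the first Chern class of the line bundle associated with a character $\tau$ is sent to $\tau$.

\begin{lem}\label{rigid}
Let $H'\subset H$ be Witt bundles of rank $r$ on $T/K$ with $H'[1/p]=H[1/p]$. Let $\tau\in K^\vee$ be non-zero, let $f\geq1$, and let $q\ge r$ be a power of $\ell$ with $2fq<d$. Suppose that $\rho_K(c_i(H/pH))\in\F_\ell\,\tau^i$ for $1\le i\le r$. Then
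\[
\rho_K\bigl(s_f([H:H'])\bigr)\in\F_\ell\,\tau^f .
\]
\end{lem}

\begin{proof}
Put $\sigma_j=\rho_K(s_j([H:H']))$ for $j\le fq$. By Proposition \ref{recurrence} and induction, $\tau^{j-r+1}$ divides $\sigma_j$ for $r\le j\le fq$. By \eqref{power}, $\tau^{fq-r+1}$ divides $\sigma_{fq}=\sigma_f^q$. Now $\tau$ is a prime element of a polynomial ring and $fq-r+1>(f-1)q$. Hence $\tau^f$ divides $\sigma_f$, which has degree $f$.
\end{proof}

\subsection{Producing exceptional curves}

\begin{lem}\label{cover}
Let $Y$ be a smooth projective surface with a faithful action of a finite group $\Gamma$. Let $C=\sum_i C_i$ be a $\Gamma$-stable disjoint union of smooth rational curves. Suppose that $C_i^2=-n<0$ for all $i$, with $p\nmid n$, and that some divisor $M$ satisfies $M\cdot C_i=1$ for all $i$. Then there exist an extension
\[
1\to\Delta\to G\to\Gamma\to1
\]
with $\Delta$ finite abelian and killed by $n$, a smooth projective surface $Y'$ with a faithful action of $G$, and an equivariant morphism $\varphi:Y'\to Y$ such that:
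\begin{enumerate}
\item[(1)] over a neighbourhood $Y^\circ$ of $C$, the morphism $\varphi$ is a finite Galois cover with group $\Delta$, \'etale away from $C$;
\item[(2)] \'etale locally along $C$, it is a disjoint union of copies of the cover $s^n=t$, where $t$ is an equation of $C$;
\item[(3)] the reduced preimage $C'$ of $C$ is a disjoint union of $(-1)$-curves, each mapping isomorphically to some $C_i$.
\end{enumerate}
\end{lem}

\begin{proof}
The line bundle $\cM=\cO(C+nM)$ has degree zero on each $C_i$. We first show that it is trivial near $C$. Choose an ample line bundle $\cL$, of degree $na_i$ on $C_i$ with $a_i\in\Z_{>0}$, such that the coherent cohomology groups $H^1(Y,\cL)$ and $H^1(Y,\cL\otimes\cM)$ vanish. Let $\cN$ be either of these two bundles. For $0\le b_i\le a_i$, the bundle $\cN(\sum b_iC_i)$ has non-negative degree on every $C_i$. Adding one curve at a time shows that its $H^1$ vanishes. The case $b_i=a_i-1$ shows that $\cN(\sum a_iC_i)$ has a section without zeros on $C$. The ratio of the two sections so obtained trivializes $\cM$ near $C$.

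Thus there is a rational function $z$ with divisor $C+nM$ on a $\Gamma$-stable neighbourhood $Y^\circ$ of $C$. Adjoin to $k(Y)$ the $n$-th roots of all $\gamma z$ with $\gamma\in\Gamma$. The resulting field is Galois over $k(Y)^\Gamma$; let $G$ be its Galois group. Let $Y'$ be the minimal resolution of the normalization of $Y$ in this field.

On $Y^\circ$ the divisor of each $\gamma z$ is congruent to $C$ modulo $n$, and units are \'etale locally $n$-th powers. So the normalization is already smooth over $Y^\circ$, and (1) and (2) hold. In particular $C'\to C$ is finite \'etale and $\varphi^*C=nC'$. Each component $C''$ of $C'$ therefore maps isomorphically to some $C_i$, and $n\,C''\cdot C''=C\cdot C_i=-n$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We construct the cycle of rational curves in \S 3.1 and the surface in \S 3.2. In \S 3.3 we define $X$ and rule out a locally free lattice.

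Fix a prime $\ell\equiv-1\pmod{8p}$ and put $f=(\ell-1)/2$. Let $\varepsilon$ be the Legendre symbol modulo $\ell$. Quadratic reciprocity and its supplements give
\[
\varepsilon(p)=1,\qquad\varepsilon(-1)=-1 .
\]
Let $\Gamma=\langle\iota\rangle$ be cyclic of order $\ell$, and let $\chi:\Gamma\to k^\times$ send $\iota$ to $\zeta$. In the ring of virtual $k$-representations of $\Gamma$, put
\[
R_\pm=\sum_{\varepsilon(a)=\pm1}\chi^a .
\]
Both $R_+$ and $R_-$ are invariant under Frobenius twist, and they are dual to each other.

For two $\Gamma$-stable $W(k)$-lattices $D,D'$ in the same representation, we define a virtual representation $[D:D']$ by the formula in the proof of Lemma \ref{class}, using composition factors. On a Dieudonn\'e module, $\gamma\in\Gamma$ acts through pullback by $\gamma^{-1}$.

\subsection{A cycle of supersingular families}

Let $E$ be a supersingular elliptic curve over $k$. Put $B=E\otimes_\Z\Z[\Gamma]=E^\ell$ and $J=B\times B$, with the product principal polarizations. The group $\Gamma$ acts on both and preserves the polarizations.

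Let $N=3$ if $p\ne3$, and $N=4$ if $p=3$. Let $S$ be the moduli scheme over $k$ of principally polarized abelian varieties $A'$ of dimension $2\ell$ with a symplectic isomorphism $\alpha:J[N]\to A'[N]$. It is smooth and carries a universal abelian scheme $\cA$. We let $\gamma\in\Gamma$ act on $S$ and on $\cA$ by replacing $\alpha$ with $\alpha\circ\gamma^{-1}$. This action extends to the minimal compactification $S^*$, a projective variety whose boundary has codimension $2\ell$ \cite[Chapter V, \S 2]{FC90}.

\begin{prp}\label{cycle}
There is an even integer $m\geq 4$ prime to $\ell$ with the following property. For $i\in\Z/m$, let $C_i$ be a copy of $\PP^1$ on which $\iota$ acts by $t\mapsto\zeta^{(-1)^i}t$. Then there are $\Gamma$-equivariant morphisms $C_i\to S$ such that:
\begin{enumerate}
\item[(1)] the points $\infty\in C_i$ and $0\in C_{i+1}$ have the same image;
\item[(2)] there is a $\Gamma$-equivariant quasi-isogeny from $J\times C_i$ to $\cA|_{C_i}$, and under the resulting identification the Dieudonn\'e modules of the fibres at $0$ and $\infty$ satisfy
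\[
[\D(\cA_0):\D(\cA_\infty)]=2(R_--R_+).
\]
\end{enumerate}
\end{prp}

\begin{proof}
\setcounter{step}{0}
\begin{step}
Let $e_\pm$ be the sum of the idempotents of the Teichm\"uller lifts of the characters in $R_\pm$. These lie in $\Z_p[\Gamma]$ because $\varepsilon(p)=1$. They give a decomposition
\[
B[p^\infty]=\cH_+\times\cH_-\times\cH_0,\qquad\cH_\pm=e_\pm B[p^\infty],\qquad\mathrm{Lie}\,\cH_\pm\cong R_\pm .
\]
The Rosati involution sends $\iota$ to $\iota^{-1}$, so the polarization makes $\cH_+$ and $\cH_-$ dual to each other. Let $\cG=\cH_+\times\cH_-$, where $\cH_+$ is taken in the first copy of $B$ and $\cH_-$ in the second. Then
\[
J[p^\infty]=\cG\times\cG^\vee\times\cH_0^2 .
\]

Let $\theta:\cG\times V\to\cG'$ be an isogeny of $p$-divisible groups over a variety $V$. There is an abelian scheme $J(\cG')$ over $V$, with a $p$-power quasi-isogeny from $J\times V$, which induces
\[
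\theta\times(\theta^\vee)^{-1}\times\mathrm{id}
\]
on $p$-divisible groups. To construct it, multiply this quasi-isogeny by a power of $p$ and divide $J\times V$ by the kernel. The polarization of $J$, transported to $J(\cG')$, is an isomorphism on the $p$-divisible group and on all prime-to-$p$ Tate modules. So it is a principal polarization. The quasi-isogeny also gives a level structure. We obtain a morphism $V\to S$.
\end{step}

\begin{step}
For the moment let $m$ be any positive even integer. For $0\le i\le m$, put
\[
\cG_i=\cH_+^{(p^i)}\times\cH_-^{(p^{m-i})},
\]
regarded as a quotient of $\cG$ by powers of Frobenius.

Fix $0\le i<m$ and consider $\cH_+^{(p^i)}\times\cH_-^{(p^{m-i-1})}$. Its Lie algebra has a basis $(v_a)_{a\in\F_\ell^\times}$ with $\iota v_a=\zeta^av_a$. Its Frobenius kernel is a direct factor of a power of $\alpha_p$, so the bracket and the $p$-operation on the Lie algebra are zero. Hence every subbundle of the constant Lie algebra over $\PP^1$ is the Lie algebra of a unique finite locally free subgroup of the Frobenius kernel.

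For each $a$ with $\varepsilon(a)=1$, choose an integer $b_a>0$ with $(-1)^ib_a\equiv2a\pmod\ell$. The lines spanned by
\[
v_{-a}+t^{b_a}v_a\qquad(\varepsilon(a)=1)
\]
extend over $t=\infty$, and their sum is a subbundle of rank $f$ over $C_i$. It is $\Gamma$-equivariant, because
\[
\iota(v_{-a}+t^{b_a}v_a)=\zeta^{-a}\bigl(v_{-a}+(\zeta^{(-1)^i}t)^{b_a}v_a\bigr).
\]
Let $\cG'$ be the quotient by the corresponding subgroup. Its fibres at $0$ and $\infty$ are $\cG_i$ and $\cG_{i+1}$.

Step 1 gives a morphism $C_i\to S$. The action of $\iota$ on $J$ induces isomorphisms $J(\cG')_t\to J(\cG')_{\iota t}$ which carry the level structure $\alpha_t\circ\iota^{-1}$ to $\alpha_{\iota t}$. So this morphism and the quasi-isogeny from $J\times C_i$ are equivariant.

Frobenius identifies $\D(\cH_\pm^{(p^{j+1})})$ with a sublattice of $\D(\cH_\pm^{(p^j)})$. Up to Frobenius twist, the quotient is the dual of the Lie algebra, hence is $R_\mp$. Thus
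\[
[\D(\cG_i):\D(\cG_{i+1})]=R_--R_+ .
\]
The dual factor contributes the negative of the dual of this class, which is again $R_--R_+$. This proves (2). It also proves (1), except that we must still identify $J(\cG_m)$ with $J(\cG_0)$.
\end{step}

\begin{step}
Let $\xi$ be a primitive $\ell$-th root of unity in characteristic zero. Let $\mathfrak o$ be the ring of integers of $\Q(\sqrt{-\ell})\subset\Q(\xi)$ and $h$ its class number. Dirichlet's formula
\[
h=-\frac1\ell\sum_{a=1}^{\ell-1}\varepsilon(a)a
\]
gives $h<\ell$. We take $m=16h$.

The prime $p$ splits in $\mathfrak o$ as $\mathfrak p\bar{\mathfrak p}$. Under $\iota\mapsto\xi$, the ring $e_+\Z_p[\Gamma]$ is the product of the completions of $\Z[\xi]$ above one of these primes, say $\mathfrak p$. Write $\mathfrak p^h=(\varpi)$. Since $\varpi-\bar\varpi$ is divisible by $\sqrt{-\ell}$, the unit $\varpi/\bar\varpi$ of $\mathfrak o[1/p]$ is congruent to $1$ modulo $1-\xi$. Now
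\[
\Z[1/p][\Gamma]=\{(x,y)\in\Z[1/p]\times\Z[1/p][\xi]\ :\ x\equiv y \bmod(1-\xi)\}.
\]
Hence $u=(1,(\varpi/\bar\varpi)^8)$ belongs to this ring, and $u\bar u=1$. The group $(\mathfrak o/N)^\times$ has order $4$ or $8$; for $N=4$ we use that $2$ splits in $\mathfrak o$. Therefore $u\equiv1\pmod N$.

Let $u$ act diagonally on $J=B\times B$. It is a $p$-power quasi-isogeny which preserves the polarization and is the identity on $J[N]$. Up to automorphisms it acts as $p^{m/2}$ on $\cH_+$, as $p^{-m/2}$ on $\cH_-$ and as $1$ on $\cH_0$.

On $\cH_\pm$, the isogenies $F^m$ and $p^{m/2}$ have the same kernel. Order the four factors $\cH_\pm$ of $J[p^\infty]$ as $(\cH_+,\cH_-;\cH_+,\cH_-)$. Up to isomorphisms of the targets, the quasi-isogenies from $J$ to $J(\cG_0)$ and to $J(\cG_m)$ are respectively
\[
(1,1;\,p^{-m/2},p^{m/2})\qquad\text{and}\qquad(p^{m/2},p^{-m/2};\,1,1).
\]
The second is the first composed with $u$. So $u$ induces an isomorphism $J(\cG_m)\to J(\cG_0)$ preserving polarizations and level structures. This completes the proof of (1).\qedhere
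\end{step}
\end{proof}

\subsection{A surface through the cycle}

\begin{prp}\label{surface}
There is a smooth projective surface $Y$ with an action of $\Gamma$ and an equivariant morphism $Y\to S$, which contains the curves $C_i$ as disjoint $\Gamma$-stable curves, compatibly with their actions and their maps to $S$, and has the following properties.
\begin{enumerate}
\item[(1)] For each $i$, there is an irreducible curve $D_i\subset Y$, fixed pointwise by $\Gamma$, which passes through $\infty\in C_{i-1}$ and $0\in C_i$.
\item[(2)] There are a power $n$ of $\ell$ and a divisor $M$ with $C_i^2=-n$ and $M\cdot C_i=1$ for all $i$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\Sigma$ be the nodal curve obtained by gluing $\infty\in C_{i-1}$ to $0\in C_i$ for all $i$, and call this node $y_i$. We have an equivariant morphism $\Sigma\to S$. Choose an equivariant closed embedding of $\Sigma$ in a projective space $\PP$ with linear action. Then $\Sigma$ embeds in the smooth variety $P=S\times\PP$. Put $P^*=S^*\times\PP$ and $e=\dim P$. The boundary $\partial=P^*\setminus P$ has dimension at most $e-3$.

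Let $y$ be a node. Because the actions on the $C_i$ alternate, $\iota$ acts on the plane $T_y\Sigma$ by one of the scalars $\zeta^{\pm1}$. Choose $\Gamma$-eigenfunctions $x_1,\dots,x_{e-2}$ in the ideal of $\Sigma$ at $y$ whose differentials cut out $T_y\Sigma$ in $T_yP$. Choose also an eigenfunction $w\in\mathfrak m_y$ whose differential is non-zero on both branches of $\Sigma$. The character of $w$ is non-trivial. So there are integers $0\le a_j<\ell$ such that each $x_jw^{a_j}$ is invariant. These choices are made separately at each node.

Let $\cL$ be the pullback of an ample line bundle on $P^*/\Gamma$. Fix invariant trivializations of $\cL$ near the nodes. Since $\dim\partial\le e-3$, every sufficiently large power of $\cL|_\partial$ has $e-2$ invariant sections without common zero. The map
\[
\mathcal I_\Sigma\longrightarrow\cO_\partial\oplus\bigoplus_y\mathcal I_{\Sigma,y}/(\mathcal I_{\Sigma,y}\cap\mathfrak m_y^{\ell+1})
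\]
is surjective. By Serre vanishing and the exactness of $\Gamma$-invariants, a large power of $\cL$ therefore has invariant sections $z_1,\dots,z_{e-2}$ which vanish on $\Sigma$, have no common zero on $\partial$, and satisfy
\[
z_j\equiv x_jw^{a_j}\pmod{\mathfrak m_y^{\ell+1}}
\]
at every node.

Blow up the nodes in $P^*$. The strict transforms of the $C_i$ become disjoint. The line $D_i=\PP(T_{y_i}\Sigma)$ in the exceptional divisor is fixed pointwise by $\Gamma$, and it meets $C_{i-1}$ at $\infty$ and $C_i$ at $0$. Call these $2m$ intersection points the corners.

Let $Y_0$ be the intersection of the strict transforms of the divisors $z_j=0$. It is projective and $\Gamma$-stable, it avoids $\partial$, and it contains every $C_i$. The $j$-th divisor meets the exceptional divisor over a node in the hypersurface defined by the leading form $x_jw^{a_j}$. So $Y_0$ contains every $D_i$. Moreover $w\neq0$ at the corners, so the $e-2$ equations have independent differentials there, even after restriction to the exceptional divisor. Hence $Y_0$ is smooth of dimension two at each corner.

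The unique irreducible component of $Y_0$ through a corner contains both curves through that corner. Going round the cycle, we see that a single component contains all the $C_i$ and $D_i$. It is $\Gamma$-stable. Let $Y$ be the minimal resolution of its normalization. This changes nothing near the corners, and the strict transforms of the smooth curves $C_i$ and $D_i$ map isomorphically to them. This gives (1).

At a corner, the tangent line of $D_i$ carries the trivial character and is transversal to the other curve. So $\Gamma$ acts trivially on the fibres of the normal bundle of $C_i$ at both $0$ and $\infty$. It follows that $\ell$ divides $C_i^2$. Blowing up a free $\Gamma$-orbit on $C_i$ lowers $C_i^2$ by $\ell$. Doing so at least once on every $C_i$, we can reach $C_i^2=-n$ for all $i$, with $n$ a large power of $\ell$. For $M$ we take the sum of one exceptional curve meeting each $C_i$.
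\end{proof}

\subsection{Non-existence of a locally free lattice}

Apply Lemma \ref{cover} to the surface of Proposition \ref{surface}. We obtain an $\ell$-group $G$ and a morphism $\varphi:Y'\to Y$. The pullback of $\cA$ to $Y'$ is $G$-equivariant through $G\to\Gamma$. By Castelnuovo's theorem, contracting all components of $C'$ gives a smooth projective surface $X'$ with an action of $G$.

Let $T$ be a complete intersection of dimension $d=\ell^3$ as in Theorem \ref{known}-(4). Put
\[
X=(X'\times T)/G,\qquad\widetilde X=(Y'\times T)/G .
\]
The actions are free, so these are smooth projective varieties of dimension $\ell^3+2$. The natural map $\pi:\widetilde X\to X$ is the blow-up of a smooth subscheme $Z$ of codimension two. The pullback of $\cA$ to $Y'\times T$ descends to a principally polarized abelian scheme $\widetilde A$ over $\widetilde X$. Let $A$ be its restriction to $X\setminus Z$.

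\begin{proof}[Proof of Theorem \ref{main}]
Part (1) holds by construction. By Theorem \ref{known}-(1), the extension $\cE_A$ exists and $\pi^*\cE_A\cong\D(\widetilde A)\otimes\Q$.

Suppose that $\cE_A$ has a locally free lattice $L$. Let $H$ and $H'$ be the Witt bundles on $\widetilde X$ attached to $\D(\widetilde A)$ and to $\pi^*L$. They have rank $r=4\ell$, and $H[1/p]=H'[1/p]$. After rescaling by a power of $p$ we may assume $H'\subset H$. Put $\beta=[H:H']$.

Let $\tau$ be the character $G\to\Gamma\xrightarrow{\chi}k^\times$; we use the same letter for its restrictions. If $y\in Y'(k)$ is fixed by a subgroup $K\subset G$, the map $t\mapsto(y,t)$ induces a morphism
\[
j_{y,K}:T/K\longrightarrow\widetilde X .
\]
Call $(y,\gamma)$ an \emph{admissible pair} if $\gamma\in G$ has order $\ell$, maps to $\iota$ and fixes $y$. For such a pair, define $\nu(y,\gamma)\in\F_\ell$ by
\[
\rho_{\langle\gamma\rangle}\bigl(j_{y,\langle\gamma\rangle}^*s_f(\beta)\bigr)=\nu(y,\gamma)\,\tau^f .
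\]
We deduce the theorem from the following claim, which is proved afterwards.

\begin{cla}\label{nu}
Let $(y,\gamma)$ be an admissible pair.
\begin{enumerate}
\item[(a)] For $\delta\in G$, we have $\nu(\delta y,\delta\gamma\delta^{-1})=\nu(y,\gamma)$.
\item[(b)] The function $\nu(\,\cdot\,,\gamma)$ is constant on every irreducible curve fixed pointwise by $\gamma$.
\item[(c)] If $y\in C'$ and $(y,\gamma')$ is also admissible, then $\nu(y,\gamma)=\nu(y,\gamma')$.
\item[(d)] Suppose that $y$ is the point above $0$ on a component $C_i'$ of $C'$ lying over $C_i$. Let $y'\in C_i'$ be the point above $\infty$. Then $(y',\gamma)$ is admissible and $\nu(y,\gamma)-\nu(y',\gamma)=2$.
\end{enumerate}
\end{cla}

Let $D'\subset Y'$ be an irreducible curve dominating $D_i$. The curve $D_i$ meets $Y^\circ$ and is not a component of $C$, so $\varphi$ is \'etale over its generic point. The inertia group of $D_i$ in $\Gamma$ is all of $\Gamma$. Hence the inertia group of $D'$ in $G$ maps isomorphically to $\Gamma$. Its generator $\gamma_{D'}$ above $\iota$ has order $\ell$ and fixes $D'$ pointwise. The group $\Delta$ permutes the possible curves $D'$ transitively. By (a) and (b), the number
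\[
\nu_i=\nu(y,\gamma_{D'})\qquad(y\in D')
\]
depends only on $i$.

Choose $C_i'$, with points $y$ and $y'$ above $0$ and $\infty$. Since $\varphi$ is finite and flat over $Y^\circ$, the point $y$ lies on a curve $D'$ dominating $D_i$, and $y'$ lies on a curve $D''$ dominating $D_{i+1}$. By (d) and (c),
\[
\nu_i=\nu(y,\gamma_{D'})=\nu(y',\gamma_{D'})+2=\nu(y',\gamma_{D''})+2=\nu_{i+1}+2 .
\]
Summing over $i\in\Z/m$ gives $2m=0$ in $\F_\ell$. This is a contradiction, because $\ell$ is odd and does not divide $m$.

It remains to prove Claim \ref{nu}.

(a) Translation by $\delta$ gives an isomorphism $T/\langle\gamma\rangle\to T/\langle\delta\gamma\delta^{-1}\rangle$ over $\widetilde X$. The maps $\rho$ and the character $\tau$ are compatible with conjugation.

(b) Let $D'$ be such a curve. The maps $j_{y,\langle\gamma\rangle}$ for $y\in D'$ are the restrictions of a single morphism $D'\times(T/\langle\gamma\rangle)\to\widetilde X$. As $D'$ is connected, the K\"unneth formula shows that they induce the same map on cohomology.

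(c) The stabilizer of $y$ has order prime to $p$, so it acts faithfully and semisimply on $T_yY'$. It preserves the tangent line of $C'$, and is therefore abelian. Thus $K=\langle\gamma,\gamma'\rangle$ is elementary abelian.

The pullback of $\widetilde A$ by $j_{y,K}$ is $(\cA_y\times T)/K$, where $K$ acts on the fibre $\cA_y$ through $\Gamma$. So $j_{y,K}^*(H/pH)$ is associated with a sum of characters of $K$ which factor through $\Gamma$. Its $i$-th Chern class is therefore sent by $\rho_K$ into $\F_\ell\,\tau^i$. Take $q=\ell^2$. Then $q\geq r$ and $2fq=(\ell-1)\ell^2<d$. Lemmas \ref{class}-(3) and \ref{rigid} give
\[
\rho_K\bigl(j_{y,K}^*s_f(\beta)\bigr)=\nu\,\tau^f
\]
for some $\nu\in\F_\ell$. Restricting to $\langle\gamma\rangle$ and to $\langle\gamma'\rangle$, we find $\nu(y,\gamma)=\nu=\nu(y,\gamma')$.

(d) The components of $C'$ are disjoint, so $\gamma$ stabilizes $C_i'$. It acts on $C_i'\cong C_i$ as $\iota$, and in particular fixes $y'$. Consider the $\PP^1$-bundle
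\[
b:V=(C_i'\times T)/\langle\gamma\rangle\longrightarrow T/\langle\gamma\rangle .
\]
The points $y$ and $y'$ give sections of $b$. Their composites with $V\to\widetilde X$ are $j=j_{y,\langle\gamma\rangle}$ and $j'=j_{y',\langle\gamma\rangle}$.

Since $C_i'$ is contracted in $X'$, the morphism $V\to X$ factors through $b$. Hence $H'|_V=b^*H_0'$ for a Witt bundle $H_0'$ on $T/\langle\gamma\rangle$. Let $H_0$ be the Witt bundle of the abelian scheme $(J\times T)/\langle\gamma\rangle$. The equivariant quasi-isogeny of Proposition \ref{cycle} identifies $H|_V[1/p]$ with $b^*H_0[1/p]$. We obtain an isomorphism
\[
b^*H_0[1/p]\cong b^*H_0'[1/p].
\]
It is pulled back from $T/\langle\gamma\rangle$, because $b_*\cW_V=\cW_{T/\langle\gamma\rangle}$. By Lemma \ref{class},
\[
\beta|_V=[H|_V:b^*H_0]+b^*[H_0:H_0'] .
\]
The last term has the same restriction to both sections. Therefore
\[
j^*\beta-j'^*\beta=[j^*H:H_0]-[j'^*H:H_0]=[j^*H:j'^*H].
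\]
This is the virtual bundle associated with $[\D(\cA_0):\D(\cA_\infty)]=2(R_--R_+)$. By Euler's criterion $a^f=\varepsilon(a)$ in $\F_\ell$, so
\[
\nu(y,\gamma)-\nu(y',\gamma)=-2\sum_{a\in\F_\ell^\times}\varepsilon(a)\,a^f=-2(\ell-1)=2 .
\]
This proves the claim and the theorem.
\end{proof}

\begin{rem}
\begin{enumerate}
\item[(1)] The proof uses only the Witt bundle of $L$. So $\cE_A$ has no locally free lattice even over $W(\cO_{X_\pf})$.
\item[(2)] Given $e\ge0$, take a power $q\ge4\ell+e$ of $\ell$ and $d>(\ell-1)q$. The same proof, with $H$ replaced by $H\oplus\cW_{\widetilde X}^{e}$, shows that the sum of $\cE_A$ and a constant isocrystal of rank $e$ has no locally free lattice.
\item[(3)] We have not determined the smallest dimension in which (Cr) can fail.
\end{enumerate}
\end{rem}

\section{Application to $p$-divisible groups over a surface}

In this section we apply Lemma \ref{cover} to a single supersingular curve. We arrange that the \'etale $p$-torsion of the generic fibre is irreducible near the contracted point. Every isogenous $p$-divisible group then differs from the given one by Frobenius twists, and no Frobenius twist is constant on the exceptional curve.

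We now let $S$ be the moduli scheme of principally polarized abelian surfaces with symplectic level $N$ structure, where $N\ge3$ is prime to $p$. The line bundle $\det\omega$ is ample on $S$ \cite[Chapter V, \S 2]{FC90}. Let $\Ha$ be the Hasse invariant. There is a non-constant morphism $C=\PP^1\to S$ with supersingular fibres, and only finitely many points of $S$ are superspecial (\cite{MB81}, \cite{KO87}). Fix a point $c\in C$ whose fibre is not superspecial. On the space $H^1(\cO)$ of this fibre, Frobenius is nilpotent of rank one.

The following fact is well known (cf.\ \cite{Ko75}). We include the short proof.

\begin{lem}\label{hasse}
The differential of $\Ha$ at the image of $c$ is non-zero.
\end{lem}

\begin{proof}
Let $\cN\subset H^1_{\mathrm{dR}}$ be the image of Frobenius. It is a horizontal Lagrangian subbundle, and $\Ha$ is the determinant of $\cN\to H^1_{\mathrm{dR}}/\omega=\omega^\vee$. At $c$, the kernel is a line $kv=\cN_c\cap\omega_c$, and the image is the annihilator of $v$. Extend $v$ to local sections $v_1$ of $\cN$ and $v_2$ of $\omega$. Up to a non-zero constant, the derivative of $\Ha$ along a tangent vector $\xi$ is
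\[
\xi\langle v_1,v_2\rangle=\langle\nabla_\xi v_1,v\rangle+\langle v,\nabla_\xi v_2\rangle .
\]
The first term vanishes because $\cN$ is horizontal and Lagrangian. The second is, up to sign, the value at $(v,v)$ of the Kodaira--Spencer form of $\xi$. Every symmetric bilinear form on $\omega_c$ is such a form, so this term is non-zero for some $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
\setcounter{step}{0}
\begin{step}
We construct $X$ and $A$. Embed $C$ in $P=S\times\PP^1$ as a graph. The Hasse invariant vanishes on $C$. By Lemma \ref{hasse}, there is a plane $\Pi\subset T_cP$ with
\[
\Pi\cap\mathrm{Ker}(d\Ha)=T_cC .
\]
In a projective closure of $P$, choose two hypersurfaces of large degree which contain $C$ and whose tangent spaces at $c$ meet in $\Pi$. The component of their intersection through $c$ is a surface which contains $C$ and is smooth at $c$. Let $Y$ be a projective resolution of it which is an isomorphism near $c$, and identify $C$ with its strict transform. A neighbourhood of $C$ in $Y$ maps to $S$.

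Blow up points of $C\setminus\{c\}$, at least one, until $C^2=-n<0$ with $n\equiv1\pmod{p(p^2-1)}$. Apply Lemma \ref{cover} with $\Gamma$ trivial and $M$ one of the exceptional curves. Choose a component $C''$ of $C'$ and contract it to a smooth point $x$. Let $X$ be a neighbourhood of $x$ whose preimage in $Y'$ maps to $S$. We obtain a principally polarized abelian surface $A$ over the blow-up of $X$ at $x$. The degree of $\det\omega_A$ on the exceptional curve $C''$ is positive.
\end{step}

\begin{step}
We show that $A_\K$ is ordinary and that the Galois group of $\K$ acts irreducibly on $H^1_{\text{\'et}}(A_{\overline{\K}},\F_p)$.

Take an arc $\Spec k[[t]]\to Y$ through $c$, transversal to $C$. By the choice of $\Pi$, we have $\ord_t\Ha=1$. Consider the Frobenius $F$ on $H^1(\cO)$ of the abelian surface over this arc. Modulo $t$ it is nilpotent of rank one. So there is a basis of the form $v,Fv$, with
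\[
F^2v=\alpha v+\alpha'Fv,\qquad\ord_t\alpha=1,\quad\ord_t\alpha'\ge1 .
\]
By Artin--Schreier theory, $H^1_{\text{\'et}}(-,\F_p)$ of the geometric generic fibre is the space of vectors fixed by $F$ over a separable closure of $k((t))$. The vector $y_1v+y_2Fv$ is fixed if and only if
\[
y_1=\alpha y_2^p,\qquad y_2=\alpha^py_2^{p^2}+\alpha'y_2^p .
\]
With $z=1/y_2$, the non-zero fixed vectors correspond to the roots of
\begin{equation}\label{igusa}
z^{p^2-1}-\alpha'z^{p^2-p}-\alpha^p .
\end{equation}
The Newton polygon shows that every root has $t$-adic valuation $p/(p^2-1)$. Put $s^n=t$. Since $np$ is prime to $p^2-1$, the polynomial \eqref{igusa} is irreducible over $k((s))$. So the Galois group of $k((s))$ permutes the non-zero vectors transitively.

By Lemma \ref{cover}-(2), the arc lifts to a morphism $\Spec k[[s]]\to Y'$ through a point of $C''$. This gives a local homomorphism $R\to k[[s]]$. The generic point of the arc maps into the open subset $U\subset\Spec R\setminus\{x\}$ over which $A$ is ordinary. Hence $U$ is non-empty and $\pi_1(U)$ acts irreducibly. As $U$ is normal and connected, the Galois group of $\K$ surjects onto $\pi_1(U)$.
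\end{step}

\begin{step}
Write $\cG=A_\K[p^\infty]$. By Step 2 and Nakayama's lemma, every Galois-stable lattice in $T_p\cG^{\text{\'et}}\otimes\Q$ is homothetic to $T_p\cG^{\text{\'et}}$. So the only finite subgroups of $\cG^{\text{\'et}}$ are the kernels of the powers of $p$. The same holds for the connected part $\cG^0$, which is dual to $\cG^{\text{\'et}}$.

Suppose that $\cG'$ is a $p$-divisible group over $R$ and that $\lambda:\cG\to\cG'_\K$ is an isogeny. The induced isogenies on connected parts and on \'etale quotients have kernels $\cG^0[p^a]$ and $\cG^{\text{\'et}}[p^b]$ for some $a,b\ge0$. Consider the quasi-isogeny
\[
\psi=p^{-b}\,F^b\circ\lambda\circ(F^a)^{-1}:\ \cG^{(p^a)}\longrightarrow(\cG'_\K)^{(p^b)} .
\]
Frobenius is an isomorphism on an \'etale $p$-divisible group, and it is $p$ times an isomorphism on a multiplicative one. So $\psi$ induces isomorphisms on the connected parts and on the \'etale quotients. Over $\overline{\K}$ it is the product of these two maps. Hence $\psi$ is an isomorphism.

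The blow-up of $\Spec R$ at its closed point is regular and integral, with function field $\K$. Both $A[p^\infty]^{(p^a)}$ and the pullback of $(\cG')^{(p^b)}$ are $p$-divisible groups over it. By Theorem \ref{known}-(2), $\psi$ extends to an isomorphism between them. The second group is constant on the exceptional curve $C''$. Therefore $(\det\omega_A)^{\otimes p^a}$ is trivial on $C''$, contrary to Step 1.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Corollary \ref{slopes}]
Take $X$, $x$ and $A$ as in Theorem \ref{local}. By Theorem \ref{known}-(1), the pullback of $\cE_A$ to the blow-up at $x$ is the Dieudonn\'e isocrystal of an abelian scheme. So $\cE_A$ has slopes in $[0,1]$ at every point of $X$.

Suppose that $\cE_A\cong\D(\cG')\otimes\Q$ as $F$-isocrystals for a $p$-divisible group $\cG'$ on a neighbourhood of $x$. The Dieudonn\'e functor is fully faithful on smooth varieties \cite{dJ95}. Hence $\cG'$ is isogenous to $A[p^\infty]$ away from $x$. Base change to $R$ contradicts Theorem \ref{local}.
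\end{proof}

\end{document}
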